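# Uniformly valid confidence intervals for variance-covariance parameters in generalized linear mixed models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct confidence intervals for variance-covariance parameters in logistic and Poisson mixed models. For every random-effects design, their asymptotic coverage is at least nominal uniformly over the parameter set, zero variances and singular covariance matrices included. Under a design condition and an identifiability condition, coverage is asymptotically exact and the intervals are locally asymptotically minimax. We verify the conditions for classes of clustered, sparse crossed and kinship designs, and for complete crossed designs, where the rates change near the boundary. The intervals are quantiles of a likelihood extended past the boundary by deconvolving the response distribution. The key result is that, under a condition on the corresponding linear mixed model alone, the local experiment is asymptotically translation invariant at every parameter. This takes the place of asymptotic normality.

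## 1 Introduction

When binary or count data are analyzed with a mixed model, the scientific question often concerns a variance: how much patients differ in risk, how much test items differ in difficulty, or how heritable a disease is. Such variances are often small, and random intercepts and slopes are often almost perfectly correlated. The parameter is then close to the boundary, where Wald and likelihood ratio intervals have no coverage guarantee. One needs coverage that is correct uniformly in the parameter.

For linear mixed models this is now available. Ekvall and Bottai (2026) obtain joint confidence regions when a ratio of spectral to Frobenius norms tends to zero. Shedden and Ekvall (2026a) obtain intervals for one component by estimating the others on a larger set, where the covariance matrix of the random effects may be indefinite. They leave generalized linear mixed models open, noting that the likelihood there is an integral over the random effects and has no evident extension. An extension can be avoided by one-step or efficient score methods (Ketz, 2018; Shedden and Ekvall, 2026b), but these require a central limit theorem and a stable information matrix along all parameter sequences.

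Such limit theorems are hard in generalized linear mixed models, even at a fixed interior point. Normal limits are known for independent clusters (Jiang et al., 2022; Gao et al., 2026). For crossed random effects, consistency of the maximum likelihood estimator is due to Jiang (2013), and asymptotic normality came only with Jiang (2025). Work on the boundary concerns tests of boundary hypotheses (Lin, 1997; Baey et al., 2019). We know of no uniform coverage result for general designs.

We address both obstacles. To extend the likelihood, we remove a small Gaussian component from the response distribution and add it to the linear predictor. The removal uses imaginary Gaussian noise, a device from the measurement error literature (Stefanski, 1989). The model changes negligibly, but its likelihood is now defined for slightly indefinite covariance matrices.

In place of a central limit theorem, we prove that the local experiment hardly changes when its center is moved. It then behaves like a location model, in which quantiles of the normalized likelihood are exact confidence limits (Pitman, 1939; see Chernozhukov and Hong, 2004, for a related use in nonregular models). Le Cam showed that limit experiments are translation invariant at almost every parameter under weak conditions (see Le Cam and Yang, 2000). Uniform coverage needs invariance at every parameter, and the boundary is a null set. We obtain it from a strong data processing inequality for the conditional law of the linear predictor. Deriving such inequalities from transportation inequalities for log-concave measures is an idea used by Braverman et al. (2016) in another setting.

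## 2 Model and proposed intervals

### 2.1 Model

For non-stochastic $X$ and $Z$ with $n$ rows, let
$$
\eta=X\beta+ZU,\qquad U\sim \mathrm N\{0,\Psi(\psi)\},\qquad \Psi(\psi)=\sum_{j=1}^r\psi_jH_j, \tag{1}
$$
with known symmetric $H_j$. Given $\eta$, the responses $Y_1,\dots,Y_n$ are independent. They are either all Bernoulli with log-odds $\eta_i$ or all Poisson with log-mean $\eta_i$. Repeating rows gives binomial responses. The parameter $\theta=(\beta,\psi)$ lies in a compact convex set $\Theta\subset\mathbb R^d$ on which $\Psi(\psi)\succeq0$, and $P_\theta$ is the law of $Y$.

For $v=(v_\beta,v_\psi)\in\mathbb R^d$, write $m(v)=Xv_\beta$ and $K(v)=Z\Psi(v_\psi)Z^{\mathsf T}$. We assume throughout that $d$ is fixed, that $v\mapsto\{m(v),K(v)\}$ is injective, and that, for a constant $C_0$,
$$
|m_i(\theta)|\le C_0,\qquad K_{ii}(\theta)\le C_0\qquad(\theta\in\Theta,\ i\le n). \tag{2}
$$
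The design and $\Theta$ may otherwise depend on $n$ in any way. In particular, the eigenvalues of $K(\theta)$ need not be bounded.

Distances are measured by the Fisher information of the linear mixed model with the same design and unit error variance. Let $\Sigma(\theta)=K(\theta)+I_n$ and $A(v,\theta)=\Sigma(\theta)^{-1/2}K(v)\Sigma(\theta)^{-1/2}$, and define
$$
\|v\|_\theta^2=m(v)^{\mathsf T}\Sigma(\theta)^{-1}m(v)+\tfrac12\|A(v,\theta)\|_F^2,\qquad
\bar a_n(\theta)=\sup_{\|v\|_\theta\le1}\max\{\|A(v,\theta)\|,\|m(v)\|_\infty\}.
$$
Here $\|\cdot\|$ is the spectral or Euclidean norm. The first term of the maximum is essentially the quantity of Ekvall and Bottai (2026). The second is a leverage for the fixed effects.

Fix integers $\omega=\omega_n$ and reals $R=R_n$ with
$$
(\log n)^{1/2}\ll\log\omega\ll\log R\ll\log n,
$$
for example $\log\omega\sim(\log n)^{2/3}$ and $\log R=(\log n)^{3/4}$. We write $x\lesssim y$ if $x\le\omega^Cy$ for a constant $C$, so $\lesssim$ hides only a factor $n^{o(1)}$. A quantity is *negligible* if it is $O(n^{-k})$ for every $k$. All bounds and limits are uniform in $\theta\in\Theta$, and $\|\cdot\|_1$ is the $L^1$ distance between laws.

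### 2.2 Extended likelihood

Let $f(y\mid x)$ be the mass function of a response with linear predictor $x$. In the Poisson case it is conditioned on $y\le\omega$, and larger counts, which have negligible probability, are recorded as $\omega$. Put $\tau=\omega^{-6}$, and let $W$ be $\mathrm N(0,\tau)$ conditioned on $|W|\le1/(4\omega)$. Using the analytic continuation of $f$ in $x$, define
$$
\tilde f(y\mid x)=\mathsf E f(y\mid x+\mathrm iW).
$$
On the extended set $\tilde\Theta=\{\theta:K(\theta)+\tau I_n\succ0\}$, the extended likelihood is
$$
L(\theta)=\tilde P_\theta(y)=\mathsf E\prod_{i=1}^n\tilde f(y_i\mid\xi_i),\qquad \xi\sim\mathrm N\{m(\theta),K(\theta)+\tau I_n\}. \tag{3}
$$

**Lemma 1.** *Let $T=\frac12\log\omega$ and let $n$ be large. Then $\tilde f(\cdot\mid x)$ is a mass function with the same support as $f$. The function $\ell=\log\tilde f(y\mid\cdot)$ satisfies $|\ell'|\le2\omega$ and $|\ell''|\le\omega^2$ on $\mathbb R$, and $\ell''\le-1/\omega$ on $[-T,T]$. For $\theta\in\Theta$, the distance $\|\tilde P_\theta-P_\theta\|_1$ is negligible.*

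### 2.3 Confidence intervals

The parameter of interest is $c^{\mathsf T}\theta$ with $c\ne0$, for instance one variance or covariance. Let $\hat\theta$ maximize $L$ over $\Theta$, and put
$$
\hat B(t)=\{\theta\in\mathbb R^d:\|\theta-\hat\theta\|_{\hat\theta}\le t\},\qquad
\mathcal S=\{\theta\in\Theta:L(\theta)\ge n^{-10d}L(\hat\theta)\}.
$$
Let $\hat\Pi$ be the probability measure on $\hat B(R)$ with density proportional to $L$. The ball is not intersected with $\Theta$.

With $\gamma=1/\log n$, let $\mathcal E$ be the observable event that
$$
\bar a_n(\hat\theta)\le R^{-50d},\qquad \mathcal S\subseteq\hat B(R^{1/2}),\qquad \hat\Pi\{\hat B(R^{1/2})\}\ge1-\gamma. \tag{4}
$$
The first inequality ensures $\hat B(R)\subset\tilde\Theta$. The other two conditions check that the likelihood is concentrated.

On $\mathcal E$, the interval $C_n(\alpha)$ runs from the $\alpha/2$ to the $1-\alpha/2$ quantile of $c^{\mathsf T}\theta$ under $\hat\Pi$. Off $\mathcal E$, it is the smallest interval containing $\{c^{\mathsf T}\theta:\theta\in\mathcal S\}$, a conservative choice in the spirit of universal inference (Wasserman et al., 2020). Removing infeasible values from the interval does not affect coverage.

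## 3 Asymptotic coverage

Fix $\theta\in\Theta$. Let $B_t=\{h:\|h\|_\theta\le t\}$ and $Q_g=\tilde P_{\theta+g}$, with expectation $\mathsf E_g$. Let $\Pi_g^t$ be the random probability measure on $B_t$ with density proportional to $h\mapsto L(\theta+g+h)$. The first result says that the local experiment, and the law of the recentered likelihood, hardly depend on $g$.

**Theorem 1.** *For all large $n$, the following hold for every design and every $\theta\in\Theta$ with $\bar a_n(\theta)\le2R^{-50d}$. If $g\in B_{R^2}$ and $1\le t\le2R$, then:*

*(i) the Le Cam distance between $\{Q_h:h\in B_t\}$ and $\{Q_{g+h}:h\in B_t\}$ is at most $R^{-3}$;*

*(ii) $|\mathsf E_0F(\Pi_0^t)-\mathsf E_gF(\Pi_g^t)|\le R^{-3}$ for every functional $F$ that is $1$-Lipschitz in $\|\cdot\|_1$.*

The hypothesis holds if $\bar a_n$ tends to zero at any polynomial rate. It involves only the linear model, and requires no independence structure, sparsity, or bound on the spectrum.

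The idea of the proof is that a local change of parameter moves each $\eta_i$ very little. Data generated at the two parameters can therefore be coupled so that they rarely differ. Log-concavity then implies that, given either data set, the other carries almost no further information.

Averaging over $g$ turns Theorem 1 into a coverage statement.

**Theorem 2.** *For every sequence of designs satisfying the assumptions of Section 2.1 and every $\alpha\in(0,1)$,*
$$
\liminf_{n\to\infty}\ \inf_{\theta\in\Theta}\ \inf_{c\neq0}\ P_\theta\{c^{\mathsf T}\theta\in C_n(\alpha)\}\ge1-\alpha .
$$

The content of Theorem 2 is that the quantile interval can be trusted whenever the check (4) is passed. The next theorem shows when it is passed, under three conditions.

- **(D)** $\sup_{\theta\in\Theta}\bar a_n(\theta)\le R^{-50d}$.
- **(S)** There is an $M\lesssim1$ such that $\sum_y\min\{P_\theta(y),P_{\theta'}(y)\}$ is negligible, uniformly over $\theta,\theta'\in\Theta$ with $\|\theta'-\theta\|_\theta>M$.
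- **(T)** For each $\theta\in\Theta$ there is a $g_0$ with $\|g_0\|_\theta\lesssim R$ and $\theta+g_0+B_{2R}\subseteq\Theta$.

Condition (S) is identifiability at the rates of the linear model, up to a factor $n^{o(1)}$. Some such condition is needed: a Bernoulli model with only an intercept and an observation-level random effect is not identified. Condition (T) says that $\Theta$ is not thin. It allows $\theta$ to be on the boundary.

We compare families of intervals by the interval score of Gneiting and Raftery (2007), integrated over levels:
$$
\mathcal L(C,s)=\int_0^1\Big[\frac\alpha2\,\mathrm{length}\{C(\alpha)\}+\mathrm{dist}\{s,C(\alpha)\}\Big]\,\mathrm d\alpha .
$$
Let $s_c(\theta)=\sup_{h\in B_1}c^{\mathsf T}h$ be the standard error in the linear model, and let $\mathcal N_\theta=\Theta\cap(\theta+B_{R^2})$.

**Theorem 3.** *If (D), (S) and (T) hold, then, uniformly in $\theta\in\Theta$ and $c\neq0$:*

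*(i) $P_\theta(\mathcal E)\to1$ and $P_\theta\{c^{\mathsf T}\theta\in C_n(\alpha)\}\to1-\alpha$;*

*(ii) with probability tending to one, $\mathrm{length}\{C_n(\alpha)\}\lesssim s_c(\theta)$;*

*(iii) with the infimum taken over all data-dependent families of intervals,*
$$
\sup_{\theta'\in\mathcal N_\theta}\mathsf E_{\theta'}\mathcal L(C_n,c^{\mathsf T}\theta')\le\{1+o(1)\}\inf_C\sup_{\theta'\in\mathcal N_\theta}\mathsf E_{\theta'}\mathcal L(C,c^{\mathsf T}\theta').
$$

The coverage proofs use only the $\hat\Pi$-mass of half-spaces whose boundary passes through $\theta$. They therefore apply unchanged to a ratio of affine functions whose denominator is positive on $\tilde\Theta$. This covers heritabilities and intraclass correlations on the latent scale.

**Example 1** (moderate spectrum). Longitudinal, nested and sparse crossed designs, and many relationship matrices, have $\|K(\theta)\|=n^{o(1)}$. Such a factor is absorbed in $\lesssim$ by the choice of $\omega$.

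**Proposition 4.** *Suppose $\Theta$ does not depend on $n$ and has non-empty interior, $\sup_\Theta\|K(\theta)\|\lesssim1$, and $\|m(v)\|^2+\|K(v)\|_F^2\gtrsim n\|v\|^2$ for all $v$. Then (D), (S) and (T) hold in each of the following cases.*

*(a) The responses are Poisson.*

*(b) The responses are Bernoulli and every row of $Z$ occurs at least twice.*

*(c) The responses are Bernoulli and $K(\theta)=\sum_j\psi_jK_j$, with $\psi_j\ge0$ and each $K_j$ having unit diagonal. Moreover, for each $j$, $\sum(K_j)_{ik}^2\gtrsim n$, the sum being over pairs $i\ne k$ at which all other $K_l$ vanish.*

Cases (a) and (b) allow unstructured covariance matrices with correlations $\pm1$. Case (c) includes binary data with sparsely crossed random intercepts or with one relationship matrix.

**Example 2** (complete crossed designs). Let there be $r\ge2$ factors with $q_1,\dots,q_r$ levels and one Bernoulli response per cell, so $n=\prod_lq_l$. The linear predictor is an intercept plus one $\mathrm N(0,\psi_l)$ effect from each factor, and $\Theta=[-C_1,C_1]\times[0,C_1]^r$.

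**Proposition 5.** *If $\min_lq_l\ge n^\delta$ for some $\delta>0$, then (D), (S) and (T) hold, and the standard error $s_c(\theta)$ for $\psi_l$ is of order $(\psi_l+q_l/n)/\sqrt{q_l}$.*

In a $q\times q$ table, the standard error thus falls from $q^{-1/2}$ to $q^{-3/2}$ as the variance approaches zero. The same interval is exact and minimax through the whole transition.

## 4 Discussion

Uniform inference in logistic and Poisson mixed models does not require a normal limit. Translation invariance suffices, and it follows from a condition on the linear model with the same design.

Several limitations remain. Condition (D) is somewhat stronger than the condition $\bar a_n\to0$ of the linear theory. We have not verified (S) for all identifiable designs, and outside the examples one must rely on the check (4). The minimax property concerns neighborhoods, so a method that exploits the constraints may be shorter at a boundary point itself. The probit link is not covered, because its curvature decays too quickly for the bound in Lemma 1. Finally, the tuning constants were chosen to simplify the proofs, and the results are asymptotic. We have not studied finite-sample behavior or efficient computation of (3).

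## Appendix A: Proofs of the asymptotic coverage results

The sample size is large, and $C$ denotes constants that may change between occurrences. The abbreviation "w.o.p." means outside an event of negligible probability. A Gaussian vector in $\mathbb R^n$ with bounded means and variances lies in $[-T,T]^n$ w.o.p., since $T^2/\log n\to\infty$.

Because $\Sigma(\theta+v)=\Sigma(\theta)^{1/2}\{I_n+A(v,\theta)\}\Sigma(\theta)^{1/2}$, nearby parameters give nearly the same norm. If $\bar a_n(\theta)\le2R^{-50d}$ and $\|\theta'-\theta\|_\theta\le3R^2$, then
$$
\|\cdot\|_{\theta'}=\{1+o(1)\}\|\cdot\|_\theta,\qquad \bar a_n(\theta')=\{1+o(1)\}\bar a_n(\theta). \tag{A.1}
$$

We use the following transportation inequality (Bobkov and Ledoux, 2000). Let $\mu$ have density $e^{-V}$ on a convex set, with $\nabla^2V\succeq H\succ0$. If $\varphi$ is $1$-Lipschitz there for the norm $(x^{\mathsf T}Hx)^{1/2}$, then for every law $\nu$,
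$$
\Big|\int\varphi\,\mathrm d\nu-\int\varphi\,\mathrm d\mu\Big|\le\{2\,\mathrm{KL}(\nu\,\|\,\mu)\}^{1/2}. \tag{A.2}
$$

**Proof of Lemma 1.** For real $x$ and complex $|z|\le1/(2\omega)$,
$$
f(y\mid x+z)=f(y\mid x)\,e^{yz}\Big/\sum_{y'}f(y'\mid x)e^{y'z}.
$$
Each exponential is within $2/3$ of one. Hence $f(y\mid\cdot)$ is analytic on this disc and $|f(y\mid x+z)|\le5f(y\mid x)$. For $j\le4$ and real $|w|\le1/(4\omega)$, Cauchy's estimates bound the $j$th derivative at $x+\mathrm iw$ by $C\omega^jf(y\mid x)$.

The function $\tilde f$ sums to one, and it is real because $W$ is symmetric. By Taylor's theorem and the same symmetry,
$$
|\partial_x^j(\tilde f-f)|\le C\tau\omega^{j+2}f\qquad(j=0,1,2).
$$
Thus $\tilde f$ has the support of $f$, and $\ell'$ and $\ell''$ differ from the corresponding derivatives of $\log f$ by $O(\omega^{-2})$.

Now $|\partial_x\log f|\le\omega$, and $-\partial_x^2\log f$ is the variance of $f(\cdot\mid x)$. This variance is at most $\omega^2/4$. For $|x|\le T$ it is at least $e^{-T}/4=\omega^{-1/2}/4$. In the Poisson case this uses that the mean is at most $\omega^{1/2}$, so conditioning changes the variance by $O(e^{-\omega})$. The derivative bounds follow.

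Let $W'\sim\mathrm N(0,\tau)$ be independent of $W$. The event $|W'+\mathrm iW|\le1/(4\omega)$ has probability at least $1-e^{-\omega^4/32}$. Conditionally on it, $W'+\mathrm iW$ is rotation invariant, so $f(y\mid x+W'+\mathrm iW)$ has mean $f(y\mid x)$ by the mean value property. Off the event, $\sum_y|f(y\mid x+W'+\mathrm iW)|\le5$. Therefore
$$
\sum_y|\mathsf E\tilde f(y\mid x+W')-f(y\mid x)|\le6e^{-\omega^4/32}.
$$
For $\theta\in\Theta$, the vector $\xi$ in (3) is $\eta$ plus independent copies of $W'$. Summing the bound over the $n$ responses proves the last claim. The Poisson truncation is negligible because $\|\eta\|_\infty\le T$ w.o.p. ∎

The next lemma shows that extra data that depend weakly on $\xi$ are almost uninformative once $Y$ is known. From here on, the $Y_i$ are independent given $\xi$, with mass functions $\tilde f(\cdot\mid\xi_i)$.

**Lemma A.1.** *Let $\mu=\mathrm N(m,S)$ with $S\succ0$, and let $\mathcal C\subseteq[-T,T]^n$ be convex with non-empty interior. Given $(\xi,Y)=(x,y)$, let $D$ have law $k_{x,y}$. Suppose that, for each $y$, the family $x\mapsto k_{x,y}$ is smooth, with Fisher information at most $\varepsilon^2(S^{-1}+\omega^{-1}I_n)$ on $\mathcal C$. Then there is a Markov kernel $\kappa$ such that, for every law $\nu$ of $\xi$,*
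$$
\|\mathrm{law}(Y,D)-\mathrm{law}(Y)\otimes\kappa\|_1\le\varepsilon\{2\,\mathrm{KL}(\nu\,\|\,\mu)\}^{1/2}+2\nu(\mathcal C^c).
$$

*Proof.* Let $\mu_y$ and $\nu_y$ be the laws of $\xi$ given $Y=y$ and $\xi\in\mathcal C$, under $\mu$ and $\nu$ respectively. Set $\kappa(\cdot\mid y)=\int k_{x,y}\,\mu_y(\mathrm dx)$.

By Lemma 1, $\mu_y$ satisfies the hypothesis of (A.2) with $H=S^{-1}+\omega^{-1}I_n$. If $|\phi|\le1$, the Cauchy–Schwarz inequality applied to the score shows that $x\mapsto\int\phi\,\mathrm dk_{x,y}$ is $\varepsilon$-Lipschitz on $\mathcal C$ for that norm. Hence
$$
\Big\|\int k_{x,y}\,\nu_y(\mathrm dx)-\kappa(\cdot\mid y)\Big\|_1\le\varepsilon\{2\,\mathrm{KL}(\nu_y\,\|\,\mu_y)\}^{1/2}.
$$
Sum over $y$ with weights $\nu(Y=y,\xi\in\mathcal C)$ and apply Jensen's inequality. By the chain rule, the weighted sum of the divergences is at most $\mathrm{KL}(\nu\,\|\,\mu)$. The event $\xi\notin\mathcal C$ contributes at most $2\nu(\mathcal C^c)$. ∎

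Let $Q(m,S)$ be the law of $Y$ when $\xi\sim\mathrm N(m,S)$.

**Lemma A.2.** *Let the entries of $m$ and $S\succ0$ be bounded by a constant. Let $0<a\le1/2$, $\|b\|_\infty\le a$ and $0\preceq\Gamma\preceq aS$. There are kernels $\kappa$ and $\kappa'$ with the following property. Whenever*
$$
\|u\|_\infty\le1,\qquad\|S^{-1/2}\Delta S^{-1/2}\|\le a,\qquad\rho^2:=\|S^{-1/2}u\|^2+\|S^{-1/2}\Delta S^{-1/2}\|_F^2\le1/a,
$$
*the laws $Q=Q(m+u,S+\Delta)$ and $Q'=Q(m+b+u,S+\Gamma+\Delta)$ have a coupling $J_{u,\Delta}$ such that $\|J_{u,\Delta}-J_{0,0}\|_1\le2\rho$ and*
$$
\|J_{u,\Delta}-Q\otimes\kappa\|_1+\|J_{u,\Delta}-Q'\otimes\kappa'\|_1\le\omega^Ca^{1/4}\rho+\text{a negligible term}.
$$
*Here $\kappa$ generates the second coordinate from the first, and $\kappa'$ the first from the second.*

*Proof.* Write $m'=m+b$ and $S'=S+\Gamma$. Let $\mu=\mathrm N(m,S)$ and $\nu=\mathrm N(m+u,S+\Delta)$, and define $\mu'$ and $\nu'$ likewise from $(m',S')$. We have $\mathrm{KL}(\nu\,\|\,\mu)\le\rho^2$. Since $S\preceq S'\preceq(1+a)S$, both $\mathrm{KL}(\nu\,\|\,\mu)$ and $\mathrm{KL}(\nu'\,\|\,\mu')$ equal
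$$
\{1+O(a)\}\big(\tfrac12\|S^{-1/2}u\|^2+\tfrac14\|S^{-1/2}\Delta S^{-1/2}\|_F^2\big). \tag{A.3}
$$

*The coupling.* Draw $\xi\sim\nu$ and $\zeta\sim\mathrm N(b,\Gamma)$ independently, and put $\xi'=\xi+\zeta$. Given these, generate triples $(\iota_i,Y_i,Y_i')$ independently over $i$, as follows. With $x=\xi_i$ and $z=\zeta_i$, set
$$
\lambda=4\omega|z|,\qquad w(y')=\lambda+\log\tilde f(y'\mid x+z)-\log\tilde f(y'\mid x).
$$
By Lemma 1, $2\omega|z|\le w\le6\omega|z|$ and $|\partial_xw|\le\omega^2|z|$. Assign mass
$$
e^{-\lambda}\tilde f(y\mid x)\ \text{ to }(0,y,y),\qquad
\tilde f(y\mid x)\,\tilde f(y'\mid x+z)\{1-e^{-w(y')}\}\ \text{ to }(1,y,y').
$$
Then $Y_i$ has mass function $\tilde f(\cdot\mid x)$ and $Y_i'$ has mass function $\tilde f(\cdot\mid x+z)$. Let $J_{u,\Delta}$ be the law of $(Y,Y')$. Only the law of $\xi$ depends on $(u,\Delta)$, so Pinsker's inequality gives $\|J_{u,\Delta}-J_{0,0}\|_1\le2\rho$.

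The conditional masses of one triple are:

- given $Y_i=y$: $e^{-\lambda}$ on $\iota_i=0$, and $\tilde f(y'\mid x+z)\{1-e^{-w(y')}\}$ on $(\iota_i,Y_i')=(1,y')$;
- given $Y_i'=y'$: $e^{-w(y')}$ on $\iota_i=0$, and $\tilde f(y\mid x)\{1-e^{-w(y')}\}$ on $(\iota_i,Y_i)=(1,y)$.

In both cases $\iota_i=1$ has probability at most $6\omega|z|$. On that event the score in $x$ is at most $3\omega$ in absolute value, because $|\partial_x\log(1-e^{-w})|\le|\partial_xw|/w\le\omega/2$. The event $\iota_i=0$ contributes at most $e^{-2\omega|z|}\omega^4z^2\le\omega^3|z|$ to the information. So, for fixed $z$, both conditional laws have Fisher information in $x$ at most $C\omega^3|z|$.

*The kernel $\kappa$.* Take $D=(\zeta,\iota,Y')$ and $\mathcal C=[-T,T]^n$. The vector $\zeta$ is independent of $(\xi,Y)$, and $\mathsf E|\zeta_i|\le C\sqrt a$. Hence the information of $D$ given $(\xi,Y)$ is at most $C\omega^3\sqrt a\,I_n$. Lemma A.1 applies with $\varepsilon\lesssim a^{1/4}$, and $\nu(\mathcal C^c)$ is negligible. Marginalizing to $Y'$ gives $\kappa$.

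*The kernel $\kappa'$.* When $(u,\Delta)=(0,0)$, the law of $\zeta$ given $\xi'=x'$ is
$$
\mathrm N\{b+\Gamma S'^{-1}(x'-m'),\ \Gamma-\Gamma S'^{-1}\Gamma\}. \tag{A.4}
$$
Define a second joint law by drawing $\xi'\sim\nu'$, then $\zeta$ from (A.4), and then the triples as before with $\xi=\xi'-\zeta$.

Relative to the joint law at $(u,\Delta)=(0,0)$, the original and second laws have densities $(\mathrm d\nu/\mathrm d\mu)(\xi)$ and $(\mathrm d\nu'/\mathrm d\mu')(\xi')$. Under the original law, $\xi\sim\nu$ and $\xi'\sim\nu'$. The divergence between the two laws is therefore $\mathrm{KL}(\nu\,\|\,\mu)-\mathrm{KL}(\nu'\,\|\,\mu')$, which is $O(a\rho^2)$ by (A.3). By Pinsker's inequality they differ by $O(\sqrt a\rho)$ in $L^1$, so it suffices to treat the second.

We apply Lemma A.1 to $(\xi',Y')$, with $D=(\zeta,\iota,Y)$ and
$$
\mathcal C=\{x'\in[-T,T]^n:\|\Gamma S'^{-1}(x'-m')\|_\infty\le\sqrt a\,T\}.
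$$
Choose coordinates in which $S'=I_n$ and $\Gamma$ is diagonal, with entries $t_j\le a/(1+a)$. There (A.4) has information $t_j/(1-t_j)\le a$ in coordinate $j$. Its information matrix is thus at most $aS'^{-1}$.

On $\mathcal C$ we also have $\mathsf E(|\zeta_i|\mid\xi'=x')\le C\sqrt a\,T$. By the chain rule for Fisher information, $D$ has information at most $aS'^{-1}+C\omega^3\sqrt a\,T I_n$. So again $\varepsilon\lesssim a^{1/4}$.

Finally, $\Gamma S'^{-1}\Gamma\preceq a^2S$. Under $\nu'$, each entry of $\Gamma S'^{-1}(\xi'-m')$ therefore has mean $O(a\rho)=O(\sqrt a)$ and variance $O(a^2)$. Hence $\nu'(\mathcal C^c)$ is negligible, and Lemma A.1 gives $\kappa'$. ∎

**Lemma A.3.** *It holds that $\tilde P_\theta(\theta\in\mathcal S)\to1$. Under (S), $\mathcal S\subseteq\theta+B_M$ w.o.p.*

*Proof.* By (2), $I_n\preceq\Sigma(\theta)\preceq(1+C_0n)I_n$, and $\Theta$ has diameter $O(n)$ in $\|\cdot\|_\theta$. Thus every subset of $\Theta$ contains an $n^{-6}$-net with $O(n^{7d})$ points.

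If $\|h\|_\theta\le n^{-6}$, then $\|m(h)\|_\infty$ and $\|K(h)\|$ are $O(n^{-5})$. Suppose an independent Gaussian vector $\zeta$, with mean and covariance of this size, is added to $\xi$. Since $|\ell'|\le2\omega$, the likelihood is multiplied by a factor between $\mathsf E\exp(-2\omega\sum_i|\zeta_i|)$ and $\mathsf E\exp(2\omega\sum_i|\zeta_i|)$. Both tend to one. Applying this to the positive and negative parts of $K(h)$ shows that $L$ changes by at most a factor two between points of $\Theta$ at distance at most $n^{-6}$.

The ratio $L(\theta')/L(\theta)$ has mean one. Markov's inequality and a union bound over a net of $\Theta$ give $\tilde P_\theta(\theta\notin\mathcal S)=O(n^{-3d})$.

If $\mathcal S\not\subseteq\theta+B_M$, then some point $\theta'$ in a net of $\Theta\setminus(\theta+B_M)$ has $L(\theta')\ge n^{-10d}L(\theta)/2$. For each $\theta'$, this has probability at most $2n^{10d}\sum_y\min\{\tilde P_\theta(y),\tilde P_{\theta'}(y)\}$. That is negligible by (S) and Lemma 1. ∎

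**Proof of Theorem 1.** Let $m=m(\theta)$, $S=K(\theta)+\tau I_n$ and $a=R^{3-50d}$. Since $S\succeq\tau\Sigma(\theta)$, every $v\in B_{R^2}$ satisfies $\|m(v)\|_\infty\le a$ and $\|S^{-1/2}K(v)S^{-1/2}\|\le a/2$. Splitting $S^{-1/2}K(g)S^{-1/2}$ into positive and negative parts gives $K(g)=\Gamma_+-\Gamma_-$ with $0\preceq\Gamma_\pm\preceq aS/2$.

Apply Lemma A.2 twice, each time with $(u,\Delta)=\{m(h),K(h)\}$ for $h\in B_t$:

1. from $(m,S)$, with $(b,\Gamma)=\{m(g),\Gamma_+\}$;
2. from $\{m+m(g),S+K(g)\}$, with $(b,\Gamma)=(0,\Gamma_-)$.

The two applications start from $\{Q_h\}$ and $\{Q_{g+h}\}$, and they end at the same family. By the triangle inequality it suffices to prove (i) and (ii), with bound $R^{-3}/2$, for one application.

Write $J_h$ for the couplings. Since $\rho\lesssim\|h\|_\theta$, we have $\|J_h-J_0\|_1\lesssim\|h\|_\theta$. The error in Lemma A.2 is at most $\varepsilon=R^{-5d-9/2}$, because $\omega^Ca^{1/4}R\le R^{11/4-25d/2}$. Taking marginals proves (i).

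For (ii), let $h$ be uniform on $B_t$ and $(Y,Y')\sim J_h$. Replacing $J_h$ by $Q\otimes\kappa$ changes the joint law of $(h,Y,Y')$ by at most $\varepsilon$. After that replacement, the posterior of $h$ given $(Y,Y')$ equals the posterior $\Pi$ given $Y$. So the actual posterior given $(Y,Y')$ is within $2\varepsilon$ of $\Pi$ in mean $L^1$ distance. The same holds for the posterior $\Pi'$ given $Y'$. Hence $\Xi=\|\Pi-\Pi'\|_1$ has mean at most $4\varepsilon$.

For any statistic $0\le\Xi\le2$ and any $0<s\le t$, averaging over $B_s$ gives
$$
\mathsf E_{J_0}\Xi\le(t/s)^d\,\frac1{|B_t|}\int_{B_t}\mathsf E_{J_h}\Xi\,\mathrm dh+\omega^Cs. \tag{A.5}
$$
With $s=R^{-4}$, this yields $\mathsf E_{J_0}\|\Pi-\Pi'\|_1=o(R^{-3})$, which proves (ii). ∎

The proof also shows that
$$
\|Q_{g+h}-Q_g\|_1\lesssim\|h\|_\theta\qquad(g\in B_{R^2},\ h\in B_{2R}). \tag{A.6}
$$

**Proof of Theorem 2.** By Lemma 1 we may work under $Q_0$. Let $\mathcal H=\{h:c^{\mathsf T}h\le0\}$ and $V_c=\hat\Pi(\theta+\mathcal H)$. We show that, for each $u\in(0,1)$ and uniformly in $c$,
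$$
Q_0(\mathcal E,\ \theta\in\mathcal S,\ V_c\le u)\le u+o(1). \tag{A.7}
$$
This suffices, by Lemma A.3. Off $\mathcal E$, the interval covers whenever $\theta\in\mathcal S$. On $\mathcal E$, it fails only if $V_c\le\alpha/2$ or $V_{-c}\le\alpha/2$.

By (A.1), the event in (A.7) is empty unless $\bar a_n(\theta)\le2R^{-50d}$, so assume this. Put $t=R/2$ and $s=3R^{1/2}$. On the event,
$$
\hat B(R^{1/2})\subseteq\theta+B_s\subseteq\theta+B_t\subseteq\hat B(R).
$$
Thus $\Pi_0^t$, shifted by $\theta$, is $\hat\Pi$ conditioned on a set of mass at least $1-\gamma$. It follows that $\Pi_0^t(B_s)\ge1-\gamma$ and $\Pi_0^t(\mathcal H)\le u+2\gamma$.

Let $\mathcal P$ be the set of measures with these two properties, and apply Theorem 1(ii) to $F(\Pi)=\{\gamma-\mathrm{dist}(\Pi,\mathcal P)\}_+$. For every $g\in B_{t/2}$, the probability in (A.7) is then at most $Q_g(\mathcal A_g)+R^{-3}/\gamma$, where
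$$
\mathcal A_g=\{y:\Pi_g^t(B_s)\ge1-2\gamma,\ \Pi_g^t(\mathcal H)\le u+3\gamma\}.
$$

It remains to average over $g$. Fix $y$ and let $G=\{g\in B_{t/2}:y\in\mathcal A_g\}$, a compact set. If $G$ is non-empty, choose $g^*\in G$ maximizing $c^{\mathsf T}g$. Then $G\subseteq g^*+(B_t\cap\mathcal H)$, and since $y\in\mathcal A_{g^*}$,
$$
\int_GQ_g(y)\,\mathrm dg\le(u+3\gamma)\int_{g^*+B_t}Q_g(y)\,\mathrm dg\le\frac{u+3\gamma}{1-2\gamma}\int_{B_{t/2+s}}Q_g(y)\,\mathrm dg .
$$
Summing over $y$ shows that the average of $Q_g(\mathcal A_g)$ over $B_{t/2}$ is at most
$$
\frac{u+3\gamma}{1-2\gamma}\Big(1+\frac{2s}t\Big)^d=u+o(1).
$$
This proves (A.7). ∎

**Proof of Theorem 3.** Write $\Pi_g=\Pi_g^{2R}$, and assume $M\ge1$. By Lemma A.3 and (A.1), if $g\in B_{R^2}$ and $\theta+g\in\Theta$, then w.o.p. under $Q_g$,
$$
\hat\theta\in\mathcal S\subseteq\theta+g+B_{2M}. \tag{A.8}
$$

*Concentration.* Take $g_0$ from (T). Let $h$ be uniform on $B_{2R}$ and $Y\sim Q_{g_0+h}$, so the posterior of $h$ is $\Pi_{g_0}$. By (A.8), its mass outside $\hat\theta-\theta-g_0+B_{2M}$ has negligible mean.

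By (A.6), inequality (A.5) holds for the family $\{Q_{g_0+h}\}$. Taking $s=1/n$ there, the same mass has mean $O(\omega^C/n)$ under $Q_{g_0}$. Using (A.8) once more gives $\mathsf E_{g_0}\Pi_{g_0}(B_{4M}^c)\le R^{-3}$. Two applications of Theorem 1(ii) now give
$$
\mathsf E_g\Pi_g(B_{4M}^c)\le3R^{-3}\qquad(g\in B_{R^2}). \tag{A.9}
$$
This holds even when the ball around $\theta+g$ extends outside $\Theta$.

On the event (A.8),
$$
\mathcal S\subseteq\theta+g+B_{4M}\subseteq\hat B(R^{1/2})\subseteq\hat B(R)\subseteq\theta+g+B_{2R}.
$$
Hence $\hat\Pi$, recentered at $\theta+g$, is $\Pi_g$ conditioned on a set containing $B_{4M}$. Its $L^1$ distance from $\Pi_g$ is at most $2\Pi_g(B_{4M}^c)$. Together with (D) and (A.9), this gives $Q_g(\mathcal E^c)=O(R^{-3}/\gamma)$.

*Parts (i) and (ii).* Take $g=0$. The event $\mathcal E\cap\{\theta\in\mathcal S\}$ has probability tending to one, and $V_{-c}=1-V_c$. Applying (A.7) to both $c$ and $-c$ shows that $V_c$ is asymptotically uniform on $(0,1)$, which proves (i). By (A.9), the length is at most $8Ms_c(\theta)$ with probability tending to one, which proves (ii).

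*Part (iii).* Scale $c$ so that $s_c(\theta)=1$. At level $\alpha$, the integrand of $\mathcal L$ is the sum of the quantile losses of the two endpoints, at levels $\alpha/2$ and $1-\alpha/2$. Equal-tailed posterior intervals are therefore Bayes rules. For the equal-tailed intervals of a distribution function $G$, the loss at $s$ equals $\int\{G(x)-1(x\ge s)\}^2\,\mathrm dx$ (Gneiting and Ranjan, 2011).

Let $F(\Pi)$ be this loss at $s=0$ for the law of $c^{\mathsf T}h$ under $\Pi$. It is $4R$-Lipschitz for measures on $B_{2R}$. Put $\mathcal R=\mathsf E_0F(\Pi_0)$. By Theorem 1(ii), $\mathsf E_gF(\Pi_g)=\mathcal R+O(R^{-2})$ for $g\in B_{R^2}$.

Consider the loss of $C_n$ at $\theta+g\in\mathcal N_\theta$. When (A.8) and $\mathcal E$ both hold, it is at most $F(\Pi_g)+8R\,\Pi_g(B_{4M}^c)$. When only (A.8) holds, it is $O(M)$. It is always bounded by a power of $n$, because $I_n\preceq\Sigma\preceq(1+C_0n)I_n$ on $\Theta$. By (A.9) and Lemma 1, the risk of $C_n$ is thus at most $\mathcal R+O(R^{-2})$ throughout $\mathcal N_\theta$.

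Let $\mathcal R^*$ be the minimax risk over $\mathcal N_\theta$. Projecting the endpoints onto the range of $c^{\mathsf T}\theta'$ over $\mathcal N_\theta$ does not increase the loss and makes it $O(R^2)$. We may therefore replace $P$ by $\tilde P$ at negligible cost.

Let $g$ be uniform on $g_0+B_R$. If $g\in g_0+B_{R-4M}$, the posterior recentered at $g$ is $\Pi_g$ conditioned on a set containing $B_{4M}$. By (A.9), the Bayes rule has risk at least $\mathcal R-O(R^{-2})$ at such $g$. Hence
$$
\mathcal R^*\ge(1-4M/R)^d\{\mathcal R-O(R^{-2})\}.
$$

Finally, (A.6) gives an $h$ with $\|h\|_\theta=c^{\mathsf T}h=\epsilon\gtrsim1$, $\epsilon\le1$, and $\|Q_{g_0+h}-Q_{g_0}\|_1\le1$. The losses of any family of intervals at two points $\epsilon$ apart sum to at least $\epsilon/2$. The two-point bound then gives $\mathcal R^*\gtrsim1$. So $R^{-2}=o(\mathcal R^*)$, and (iii) follows. ∎

**Proof of Proposition 4.** Since $\Theta$ contains a fixed ball, linearity gives $\|K(v)\|\lesssim\|v\|$ and $\|m(v)\|_\infty\le C\|v\|$. Hence $\sqrt n\|v\|\lesssim\|v\|_\theta\lesssim\sqrt n\|v\|$ and $\bar a_n\lesssim n^{-1/2}$, which is (D). Shrinking that ball toward $\theta$ by the factor $\omega^CR/\sqrt n$ gives (T).

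For (S), let primes denote quantities at $\theta'$. It suffices to show that either $\theta$ and $\theta'$ can be tested with negligible errors, or
$$
\|m'-m\|^2+\|K'-K\|_F^2\lesssim1. \tag{A.10}
$$
In case (a), split each count at random into two halves. This gives a Poisson model in which every row of $Z$ occurs twice. Let $p=\mathsf EY$ and $\Omega=\mathrm{cov}(Y)$.

*Tests.* Let $\|w\|=1$, and let $B$ be symmetric with zero diagonal and $\|B\|_F=1$. We claim that, w.o.p.,
$$
|w^{\mathsf T}(Y-p)|+|(Y-p)^{\mathsf T}B(Y-p)-\mathrm{tr}(B\Omega)|\lesssim1 .
$$
In the Poisson case, clipping $\eta_i$ to $[-T,T]$ and $Y_i$ at $\omega$ changes the law and the first two moments negligibly. Write $Y-p=e+u$ with $u=\mathsf E(Y\mid\eta)-p$.

The vector $u$ is centered and is a $\lambda$-Lipschitz function of a standard Gaussian vector, with $\lambda\lesssim1$. The Poincaré inequality gives $\mathsf E\|Bu\|^2\le\lambda^2$, and Gaussian concentration then bounds $w^{\mathsf T}u$ and $\|Bu\|$. The gradient of $u^{\mathsf T}Bu$ has norm at most $2\lambda\|Bu\|$. Its deviation from the mean $\mathrm{tr}(B\Omega)$ is therefore bounded by the Gaussian inequality $\|\varphi-\mathsf E\varphi\|_{L^k}\le C\sqrt k\,\|\nabla\varphi\|_{L^k}$ (Pisier, 1986), with $k=\lceil\log n\rceil$.

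Given $\eta$, the entries of $e$ are independent, centered and bounded by $\omega$. The Hoeffding and Hanson–Wright inequalities (Vershynin, 2018) bound $w^{\mathsf T}e$, $e^{\mathsf T}Bu$ and $e^{\mathsf T}Be$. This proves the claim.

Taking $w$ proportional to $p'-p$ gives a test unless $\|p'-p\|\lesssim1$. In that case, changing the centering from $p'$ to $p$ changes the quadratic form by $\lesssim1$ w.o.p. Taking $B$ proportional to the off-diagonal part of $\Omega'-\Omega$ then gives a test unless that part has norm $\lesssim1$. We may thus assume
$$
\|p'-p\|^2+\sum_{i\ne k}(\Omega'_{ik}-\Omega_{ik})^2\lesssim1. \tag{A.11}
$$

*Inverting the moments.* Join $(m,K)$ to $(m',K')$ by the path along which $p$ and $K$ are linear. The mean $m_i$ is a smooth function of $(p_i,K_{ii})$ and stays bounded. Let dots denote derivatives along the path. We show that, for $i\ne k$,
$$
\dot\Omega_{ik}=e_{ik}\Big\{\dot K_{ik}-K_{ik}\Big(\frac{\vartheta_{ik}\dot K_{ii}}{2K_{ii}+4}+\frac{\vartheta_{ki}\dot K_{kk}}{2K_{kk}+4}\Big)\Big\}+O(|K_{ik}|)(|\dot p_i|+|\dot p_k|), \tag{A.12}
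$$
where $1/C\le e_{ik}\le C$ and $0\le\vartheta_{ik}\le1$. In the Poisson case this holds with $\vartheta_{ik}=0$, since $\Omega_{ik}=p_ip_k(e^{K_{ik}}-1)$.

In the Bernoulli case, let $\sigma$ be the logistic function, $\sigma_i=\sigma(\eta_i)$ and $\sigma_i'=\sigma'(\eta_i)$. Gaussian interpolation gives
$$
\dot\Omega_{ik}=e_{ik}\dot K_{ik}+\mathrm{cov}(\phi_i,\sigma_k)+\mathrm{cov}(\phi_k,\sigma_i),
$$
with $e_{ik}=\mathsf E\sigma_i'\sigma_k'$ and $\phi_i=\dot m_i\sigma_i'+\dot K_{ii}\sigma''(\eta_i)/2$. Let $\pi$ be the law of $\eta_i$ tilted by $\sigma'$. Since $\sigma''=\sigma'(1-2\sigma)$ and $\mathsf E\phi_i=\dot p_i$,
$$
\phi_i=\dot p_i\,\sigma_i'/\mathsf E\sigma_i'-\dot K_{ii}\,\sigma_i'(\sigma_i-\mathsf E_\pi\sigma).
$$
The first term contributes $O(|K_{ik}\dot p_i|)$. The second contributes $-\dot K_{ii}(\mathsf E\sigma_i')\,\mathrm{cov}_\pi(\sigma,\chi)$, where $\chi(x)=\mathsf E(\sigma_k\mid\eta_i=x)$. This vanishes if $K_{ii}=0$.

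Otherwise $\chi'(x)=(K_{ik}/K_{ii})\mathsf E(\sigma_k'\mid\eta_i=x)$, so the covariance has the sign of $K_{ik}$. The density of $\pi$ is $e^{-V}$ with $V''=2\sigma'+1/K_{ii}$. For such a measure, Menz and Otto (2013, Lemma 2.11) prove
$$
|\mathrm{cov}_\pi(\sigma,\chi)|\le\sup|\sigma'/V''|\ \mathsf E_\pi|\chi'|.
$$
As $\sigma'\le1/4$, the supremum is at most $K_{ii}/(2K_{ii}+4)$. Also $(\mathsf E\sigma_i')\mathsf E_\pi|\chi'|=e_{ik}|K_{ik}|/K_{ii}$. This proves (A.12).

We next show $\sum_i\dot K_{ii}^2\lesssim1$. In cases (a) and (b), match the indices cyclically within each group of equal rows of $Z$. For a matched pair, $K_{ik}=K_{ii}=K_{kk}$, so the braces in (A.12) equal $\dot K_{ii}$ times a number at least $2/(C_0+2)$. Integrating along the path, squaring and summing gives the bound, by (A.11).

In case (c), $K_{ii}=s:=\sum_j\psi_j$, and by symmetry we may assume $\dot s\ge0$. The numbers $\dot\psi_j(s+2)-\psi_j\dot s$ are constant along the path and sum to $2\dot s$. Choose $j$ for which this number is at least $2\dot s/r$. For a pair at which all other $K_l$ vanish, the braces equal $(K_j)_{ik}$ times a number at least $\dot s/C$. Therefore
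$$
|(K_j)_{ik}|\,\dot s\le C|\Omega'_{ik}-\Omega_{ik}|+C|(K_j)_{ik}|(|\dot p_i|+|\dot p_k|).
$$
The rows of $K_j$ have norm $\lesssim1$, so squaring and summing gives $n\dot s^2\lesssim1$.

Finally, put $d_i=|\dot p_i|+|\dot K_{ii}|$, so that $\sum_id_i^2\lesssim1$. Then $|m_i'-m_i|\le Cd_i$, and (A.12) gives
$$
|\dot K_{ik}|\le C|\Omega'_{ik}-\Omega_{ik}|+C(|K_{ik}|+|K'_{ik}|)(d_i+d_k).
$$
The rows of $K$ and $K'$ have norm $\lesssim1$, and (A.10) follows. ∎

**Proof of Proposition 5.** Let $n_l=n/q_l$, which is at least $n^\delta$, and write $v=(v_0,v_1,\dots,v_r)$. The matrix $A(v,\theta)$ has eigenvalue $n_lv_l/(1+n_l\psi_l)$ with multiplicity $q_l-1$, for each $l$. On the constant vector its eigenvalue is $\sum_ln_lv_l/(1+\sum_ln_l\psi_l)$, and it is zero elsewhere. Hence $\|v\|_\theta^2$ is within constant factors of $\sum_{l=0}^rv_l^2/s_l^2$, where
$$
s_0^2=\frac1n+\sum_l\frac{\psi_l}{q_l},\qquad s_l=\frac{\psi_l+1/n_l}{\sqrt{q_l}}\le Cs_0\le Cn^{-\delta/2}.
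$$
This gives the stated standard errors and $\bar a_n\le Cn^{-\delta/2}$, hence (D). Moving coordinate $l$ by $CRs_l$ toward the middle of its range gives (T). By (A.1), condition (S) follows if some estimator has error $\lesssim s_l$ in each coordinate w.o.p. We construct one.

Group the levels of factor $l$ into $\lfloor q_l/2\rfloor$ disjoint pairs. For one pair, let $D\sim\mathrm N(0,2\psi_l)$ be the difference of the two effects. Match the cells of the two levels that agree in all other factors, giving $n_l$ matches. Condition on all random effects and on which matches have unequal responses. The differences of those responses are then independent signs with mean $\tanh(D/2)$.

When $\|\eta\|_\infty\le T$, each match has unequal responses with probability at least $\omega^{-1/2}/2$. So w.o.p. there are at least $k=\lceil n_l/\omega\rceil$ such matches. Keep the first $k$ signs. For the analysis, complete the sample with independent signs of the same mean if there are fewer. The resulting samples are independent and identically distributed over the pairs of levels.

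If $\bar x$ is the mean of one sample, then $\Xi=(k\bar x^2-1)/(k-1)$ satisfies $|\Xi|\le1$ and
$$
\mathsf E\,\Xi=\chi(\psi_l):=\mathsf E\tanh^2(D/2).
$$
By Hoeffding's inequality and the Gaussian tail of $D$, $|\Xi|\lesssim\psi_l+1/n_l$ w.o.p. Truncating at this level and applying Hoeffding's inequality again, the average of $\Xi$ over the pairs estimates $\chi(\psi_l)$ with error $\lesssim s_l$ w.o.p. The derivative of $\chi$ is continuous and positive on $[0,C_1]$, with value $1/2$ at zero. Inverting $\chi$ therefore estimates $\psi_l$ with error $\lesssim s_l$.

For the intercept, the overall mean $\bar Y$ is within $\lesssim n^{-1/2}$ of $\mathsf E(\bar Y\mid U)$ w.o.p. The latter is a Lipschitz function of the standardized random effects, with constant at most $s_0$. Thus $\bar Y$ estimates its expectation with error $\lesssim s_0$ w.o.p. That expectation is a smooth function of $(\beta,\sum_l\psi_l)$ whose derivative in $\beta$ is bounded away from zero. Substituting the variance estimates and solving for $\beta$ gives error $\lesssim s_0$, since $s_l\le Cs_0$. ∎
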